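\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{Theorem*}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\def\CC{\mathbb C}\def\QQ{\mathbb Q}\def\ZZ{\mathbb Z}\def\NN{\mathbb N}\def\AA{\mathbb A}
\def\cO{\mathcal O}\def\cU{\mathcal U}\def\cT{\mathcal T}\def\cB{\mathcal B}
\def\cS{\mathcal S}\def\cC{\mathcal C}\def\frs{\mathfrak s}\def\frX{\mathfrak X}
\def\ck{\check}\def\la{\langle}\def\ra{\rangle}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\HH}{HH}\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\dlog}{dlog}

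\begin{document}
\title{Topological Mirror Symmetry for Cluster Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fock and Goncharov pair a cluster $\mathcal A$-variety with the $\mathcal X$-variety of the Langlands dual seed. We prove that the two have mirror Hodge numbers when the second is regarded as an orbifold. This is the mirror $P=W$ conjecture for these pairs. We assume full rank, smoothness and the existence of theta bases, but neither skew-symmetry nor any form of acyclicity. The proof puts both spaces in one algebraic family of quantum cluster algebras, one at $q=1$ and the other at a root of unity, and computes the Hochschild homology of the generic member at each end.
\end{abstract}
\maketitle

\section{Introduction}

Cluster varieties are built by gluing algebraic tori, and they occur in pairs. Fock and Goncharov \cite{FG} attach an $\mathcal A$-variety to a seed and an $\mathcal X$-variety to the Langlands dual seed, and they conjecture that the two are mirror. Gross, Hacking and Keel \cite{GHK} described both, up to codimension two, by blowing up toric varieties. Gammage and Le \cite{GL} proved homological mirror symmetry for these \emph{truncated} cluster varieties and left open the case of the affine varieties which arise in representation theory. Hu and Shende \cite{HS} have since proved homological mirror symmetry for the affine varieties when the seed has full rank and is sink-recurrent. See also \cite{Hl} for acyclic seeds.

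This paper concerns the oldest prediction of mirror symmetry, the reflection of Hodge numbers. Write $h^{a,b}(U)=\dim\Gr_F^aH^{a+b}(U)$. Mirror log Calabi--Yau varieties of dimension $n$ should satisfy
\begin{equation}\label{eq:mirror}
h^{a,b}(U)=h^{n-a,b}(U^\vee).
\end{equation}
For affine varieties, the mirror $P=W$ conjecture of Harder, Katzarkov and Przyjalkowski \cite{HKP} amounts to \eqref{eq:mirror} together with the statement that both cohomology rings are Hodge--Tate. They propose cluster varieties as a case to examine.

There are three difficulties. Cohomology depends on the strata that truncation removes, and no formula for it is known in general. A cluster variety and its Langlands dual need not be related by a finite map. Finally, \eqref{eq:mirror} fails already for surfaces unless $U^\vee$ is given an orbifold structure and its twisted sectors are counted. We prove the orbifold form of \eqref{eq:mirror} without computing either side.

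\subsection{The mirror pair and plan of the paper}
Let $U$ be the spectrum of the upper cluster algebra of a skew-symmetrizable seed of full rank. Its mirror is a quotient stack $U^\vee=[\ck U/\Gamma]$. Here $\ck U$ is an $\mathcal A$-variety with the Langlands dual exchange matrix, and $\Gamma$ is a finite abelian group. The coarse space of $U^\vee$ is the affinization of the dual $\mathcal X$-variety. The character group $\Gamma^*$ acts on $U$, so each $\gamma\in\Gamma$ determines an isotypic summand $H^*(U)_\gamma$. The same element determines a twisted sector
\[
H^i_\gamma(U^\vee)=\Big(\bigoplus_{Z\subset \ck U^\gamma}H^{i-2f_Z}(Z)(-f_Z)\Big)^\Gamma ,
\]
where $Z$ runs over the components of the fixed locus and $2f_Z=\operatorname{codim}Z$. The sum of these sectors is the orbifold cohomology $H^*_{\rm orb}(U^\vee)$.

We call the seed \emph{regular} if $U$ and $\ck U$ are smooth varieties whose coordinate rings have theta bases. Every sink-recurrent seed of full rank is regular. So is every quiver of full rank which has a reddening sequence and a smooth cluster variety (Remark~\ref{rem:regular}).

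\begin{Theorem*}
For a regular seed, $H^*(U)$ and $H^*_{\rm orb}(U^\vee)$ are Hodge--Tate, and
\[
h^{a,b}(U)=h^{n-a,b}_{\rm orb}(U^\vee).
\]
More precisely, $h^{a,b}(U)_\gamma=h^{n-a,b}_\gamma(U^\vee)$ for every $\gamma\in\Gamma$.
\end{Theorem*}

The idea is that $U$ and $U^\vee$ are deformation equivalent as noncommutative spaces. Let $\ck\cU_q$ be the quantum upper cluster algebra of $\ck U$. At $q=1$ the crossed product $\ck\cU_q\rtimes\Gamma$ describes the stack $U^\vee$. At a suitable root of unity it is an Azumaya algebra on $U$. In a formal neighborhood of either point, Hochschild homology is known to compute cohomology. The difficulty is that these algebras are infinite dimensional, so completing them could change their homology. We prove that it does not, by extending the quantization over a compactification. As a by-product we obtain the following.

\begin{Theorem*}
For a regular seed, the quantum upper cluster algebra $\cU_q$ satisfies
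\[
\dim_{\CC(q)}\HH_j\big(\cU_q\otimes\CC(q)\big)=\dim H^{n-j}(U).
\]
\end{Theorem*}

Section~\ref{sec:cluster} describes the mirror pair and its compactifications. Section~\ref{sec:quantum} shows that quantum theta functions have the same Newton polytopes as classical ones, although they need not be positive, and studies the root of unity. Section~\ref{sec:mirror} proves the two theorems.

\subsection{Relation to earlier work}
The cohomology of cluster varieties was studied by Lam and Speyer \cite{LS}. For quivers of full rank with the Louise property they proved that it is Hodge--Tate and satisfies $h^{a,b}=h^{n-a,b}$. This gives \eqref{eq:mirror} for such a quiver when $U^\vee\cong U$. Harder \cite{Ha} explained this symmetry for varieties with a log symplectic compactification, and we use his argument. Neither work compares two different varieties. To our knowledge, the identity with twisted sectors and Langlands duality is new even for the sink-recurrent seeds of \cite{HS}. Its form is that of the Hausel--Thaddeus conjecture \cite{HT}, proved for Higgs bundles in \cite{GWZ}. That proof uses dual Hitchin fibrations, which are not available here.

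Several ingredients are borrowed. The quantum Frobenius map, and the relation between quantization and Langlands duality, are due in the cluster setting to Fock and Goncharov \cite{FG}. Mandel \cite{Ma} proved a quantum Frobenius formula for theta functions. The use of symplectic leaves to control Azumaya loci comes from Brown and Gordon \cite{BG}; see also \cite{GJS,MNTY}. For skew-symmetric seeds, Theorem~\ref{thm:theta} follows from the positivity theorem of Davison and Mandel \cite{DM} and from \cite{CMMM}.

\subsection{Future questions}
We do not treat singular cluster varieties, for which a statement should involve intersection cohomology or stacks on both sides. We also do not relate our comparison to the equivalences of \cite{GL,HS}. It would be interesting to know whether it is the map they induce on periodic cyclic homology.

\subsection*{Notation}
We work over $\CC$. For dual lattices $N,M$ we write $T_N=\Spec\CC[M]$, with characters $z^u$ for $u\in M$. A vector $\nu\in N$ defines a monomial valuation, which sends a Laurent polynomial to the minimum of $\nu$ on its Newton polytope. We put $R=\CC[q^{\pm1}]$. A check marks objects attached to the dual seed.

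\section{Cluster varieties and their compactifications}\label{sec:cluster}

\subsection{Dual seeds}
\begin{Definition}
A \emph{seed} $\frs$ of full rank consists of a lattice $N$ of rank $n$ with dual $M$, vectors $\psi_1,\dots,\psi_r$ forming part of a basis of $N$, and linearly independent $\chi_1,\dots,\chi_r\in M$. We require the matrix $\la\chi_i,\psi_j\ra/\ell_i$ to be skew-symmetric for some positive integers $\ell_i$. Put
\[
\Psi_i(z^u)=z^u(1+z^{\chi_i})^{\la\psi_i,u\ra},\qquad
\cU=\{f\in\CC[M]\mid \Psi_if\in\CC[M]\text{ for all }i\},\qquad U=\Spec\cU .
\]
\end{Definition}

By \cite{BFZ}, $\cU$ is the upper cluster algebra with frozen variables inverted. It is the ring of functions on the union of $T_N$ and the $r$ adjacent tori. If $\cU$ is finitely generated, this union is open in $U$ and its complement has codimension at least two. The complement of $T_N$ is the union of the principal divisors $E_i$ of the unfrozen cluster variables. The components of $E_i$ correspond to those of $\{z^{\chi_i}=-1\}$.

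\begin{Definition}
Choose a sublattice $\ck N\subset M$ of finite index in which the $\chi_i$ form part of a basis, and let $\ck M\supset N$ be its dual. The \emph{dual seed} has lattice $\ck N$ and vectors $\ck\psi_i=\chi_i$, $\ck\chi_i=-\psi_i$. The group $\Gamma=M/\ck N$ acts on $\ck U$ by $z^u\mapsto e^{2\pi i\la\gamma,u\ra}z^u$, and $\Gamma^*\subset T_N$ acts on $U$ by translation. The \emph{mirror} of $U$ is $U^\vee=[\ck U/\Gamma]$.
\end{Definition}

The invariant functions on $\ck U$ are the elements of $\CC[N]$ which stay Laurent under the maps $z^u\mapsto z^u(1+z^{\psi_i})^{\la\chi_i,u\ra}$. These are the functions on the dual $\mathcal X$-variety.

\begin{Example}\label{ex:basic}
Let $U=\{xx'=1+y^d\}\subset\CC^2\times\CC^\times$. Then $\ck U=\{xx'=1+y\}$, and $\Gamma=\ZZ/d$ acts on $x,x'$ with weights $1,-1$. Both surfaces have $h^{0,0}=h^{1,0}=h^{2,0}=1$. In addition $h^{1,1}(U)=d-1$. These last classes correspond to the $d-1$ twisted sectors at the fixed point of $\ck U$.
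\end{Example}

Gross, Hacking, Keel and Kontsevich \cite{GHKK} define a formal series $\theta_u$ for each $u\in M$. It is $z^u$ times a power series in the $z^{\chi_i}$ with constant term $1$, and it equals $z^u$ if all $\la\psi_i,u\ra\geq0$. We say that $\cU$ \emph{has a theta basis} if the $\theta_u$ are Laurent polynomials and form a basis of $\cU$. In that case let $P(u)$ be the Newton polytope of $\theta_u$. We use two facts.
\begin{itemize}
\item \emph{Positivity} \cite{GHKK}. The theta functions and their structure constants have nonnegative coefficients. In particular $\theta_u^p-\theta_{pu}$ has nonnegative coefficients, so $P(pu)\subset pP(u)$.
\item \emph{Valuative independence} \cite{CMMM}. A monomial valuation of $\sum c_u\theta_u$ is the minimum of its values on the $\theta_u$ with $c_u\ne0$. Equivalently, the Newton polytope of the sum contains each such $P(u)$.
\end{itemize}

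\begin{Definition}
The seed is \emph{regular} if $U$ and $\ck U$ are smooth of finite type and both $\cU$ and $\ck\cU$ have theta bases.
\end{Definition}

\begin{Remark}\label{rem:regular}
A reddening sequence for $\frs$ is also one for its dual, and it gives both theta bases \cite[Proposition~0.14]{GHKK}. For a quiver, $U$ and $\ck U$ differ only in their frozen directions. They then agree up to tori and finite \'etale covers, so one is smooth if the other is. Sink-recurrent seeds and their duals are locally acyclic, hence smooth in full rank \cite{Mu}. They have reddening sequences because this property survives mutation and the addition of a sink \cite{CL}.
\end{Remark}

From now on $\frs$ is regular. Adding a frozen coordinate multiplies $U$ and $\ck U$ by $\CC^\times$. By the K\"unneth formula we may therefore assume that $n=2m$ is even.

\begin{Lemma}\label{lem:iota}
After rescaling the $\ell_i$, there is a skew-symmetric injection $\iota\colon M\to 2N$ with $\iota(\chi_i)=\ell_i\ck\chi_i$.
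\end{Lemma}
\begin{proof}
Let $N_0\subset N_\QQ$ be the span of the $\psi_i$. The equations $\sigma(\psi_i,-)=-\chi_i/\ell_i$ determine a skew form $\sigma$ on $N_\QQ$ up to forms pulled back from $N_\QQ/N_0$. The space $V=\bigcap\ker\chi_i$ has dimension $n-r$, and $V\cap N_0$ is the radical of $\sigma|_{N_0}$. So $V/(V\cap N_0)$ has even dimension. It embeds in $N_\QQ/N_0$, so we can choose $\sigma$ to be nondegenerate on it. The radical of $\sigma$ then lies in $N_0$, and it is zero because the $\chi_i$ are independent. Take a divisible multiple of $\sigma^{-1}$.
\end{proof}

Let $(Y,G)$ denote either $(U,\Gamma^*)$ or $(\ck U,\Gamma)$, and let $T\subset Y$ be the seed torus. The form $\iota^{-1}$, respectively $\iota$, defines an invariant symplectic form $\sigma$ on $T$. It is preserved by the mutations, so it extends to a $G$-invariant symplectic form on $Y$.

\begin{Lemma}\label{lem:H2}
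We have $\Pic(Y)^G\otimes\QQ=0$, and $H^2(Y)^G$ is pure of type $(2,2)$.
\end{Lemma}
\begin{proof}
We treat $U$; the other case is symmetric. Write $\chi_i=dv$ with $v\in M$ primitive. As $\chi_i$ is primitive in $\ck N$, the class of $v$ in $M/\ck N$ has order $d$. Hence $G$ permutes the $d$ components of $E_i$ transitively. The components of all the $E_i$ generate $\Pic(Y)$ and span the kernel of $H^2(Y)\to H^2(T)$. Each $E_i$ is principal, so neither group has nonzero rational invariants.
\end{proof}

\subsection{Log symplectic compactifications}
We need a compactification on which $\sigma$ has no zeros as a logarithmic form.

\begin{Proposition}\label{prop:compact}
There is a $G$-equivariant projective compactification $X$ of $Y$, with boundary $D=D_1+\dots+D_k$, having the following properties.
\begin{enumerate}
\item The order of vanishing along $D_j$ is a monomial valuation $\nu_j$.
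\item Some Cartier divisor $A=\sum A_jD_j$ with all $A_j>0$ is ample, and the ring $S=\bigoplus_{\alpha\in\NN^k}H^0(X,\sum\alpha_jD_j)\,t^\alpha$ is finitely generated.
\item Let $W\subset\Spec S$ be the open set where some element of degree $pA$, $p>0$, does not vanish. Then $t\colon W\to\AA^k$ is smooth with fiber $Y$ over $(1,\dots,1)$, and $\sigma$ extends to a relative symplectic form.
\end{enumerate}
Thus $\frX=[W/\mathbb G_m^k]$ is a smooth proper Deligne--Mumford stack with coarse space $X$ and normal crossings boundary, and $\sigma$ is a nondegenerate section of $\Omega^2_\frX(\log D)$.
\end{Proposition}
\begin{proof}
Choose an equivariant simple normal crossings compactification $(X_0,D_0)$ with an ample invariant effective divisor $A_0$ whose support is $D_0$. The form $\sigma^m$ is logarithmic, so $K_{X_0}+D_0$ is equivalent to an effective divisor $E$ supported on $D_0$. It has Iitaka dimension zero because $Y$ contains a torus.

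Trading $\varepsilon A_0$ for a general invariant divisor equivalent to it turns $(X_0,D_0)$ into a klt pair with big boundary. By \cite{BCHM}, in the equivariant form of \cite{Pr}, the minimal model program with scaling of $A_0$ ends with a dlt pair $(X,D)$. On it, invariant divisors are $\QQ$-Cartier and $K_X+D$ is semiample. Hence $E$ has been contracted, and the transform of $A_0$ is nef. All contracted curves lie in the support of $E$, so $Y$ is an open subset of $X\setminus D$ whose complement contains no divisor. Since $Y$ is affine, $Y=X\setminus D$.

The invariant volume form $\sigma^m$ of $T$ has a pole along each $D_j$, which implies (1). In particular $D_j$ is $G$-invariant and $\QQ$-Cartier. By Lemma~\ref{lem:H2}, some ample divisor is supported on $D$. Adding a large multiple of the transform of $A_0$ makes its coefficients positive. Then $(X,D-\varepsilon A)$ is klt and log Fano, so $S$ is finitely generated \cite{BCHM}. This proves (2).

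For (3), note that $W$ is the relative spectrum of $\bigoplus_{\alpha\in\ZZ^k}\cO_X(\sum\alpha_jD_j)$. Locally on $X$, choose an equation for a Cartier multiple of each $D_j$, extract the corresponding roots $\tau_j$, and normalize. This gives a cover $X'$ which is \'etale over $Y$ and in codimension one. Moreover $X'\times\mathbb G_m^k$ is an \'etale cover of $W$, on which $t_j$ is $\tau_j$ times the $j$th coordinate. It suffices to show that $X'$ is smooth and that the divisors $D_j'=\{\tau_j=0\}$ cross normally. Nondegeneracy then follows because $\sigma^m$ generates $K_X+D$.

Work in an analytic germ of $X'$, and discard the $D_j'$ that miss it. The pair $(X',\sum D_j')$ is dlt. So $D_1'$ is normal with rational singularities, and each $D_1'\cap D_j'$ is normal, hence irreducible \cite[Theorem~4.16]{Ko}. Since $D_1'$ is Cartier, the pair has normal crossings in codimension one on $D_1'$. The residue of $\sigma$ along $D_1'$ is a closed logarithmic $1$-form, with constant residues $a_j$ along $D_1'\cap D_j'$. After subtracting $\sum_{j>1}a_j\dlog\tau_j$, it is regular on the smooth locus of $D_1'$. It then extends to a resolution $\pi$ by \cite{KeS}, and it is exact because $R^1\pi_*\CC=0$. Thus the residue is the restriction of a form
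\[
\vartheta=\textstyle\sum_{j>1}a_j\dlog\tau_j+dh,\qquad h\in\cO_{X'}.
\]
On the normal crossings locus, let $\xi$ be the logarithmic vector field with $\sigma(\xi,-)=\vartheta$. Along $D_1'$ it agrees with $\tau_1\partial_{\tau_1}$ as a section of the logarithmic tangent bundle. Hence $\xi_1=\xi/\tau_1$ is regular, is tangent to $D_j'$ for $j>1$, and satisfies $\xi_1(\tau_1)=1$ on $D_1'$. By normality, $\xi_1$ is a vector field on the whole germ.

Construct $\xi_j$ in the same way for each $j$. Their successive flows identify the germ with $Z\times\Delta$, where $Z=\bigcap D_j'$ and $\Delta$ is a polydisk with its coordinate hyperplanes as boundary. The complement of the boundary is \'etale over $Y$, so $Z$ is smooth.
\end{proof}

Let $\gamma\in G$, and let $Z$ be a component of $Y^\gamma$. The fixed locus $W^\gamma$ is again smooth and symplectic over $\AA^k$. So $Z$ has even dimension $2s$ and inherits a log symplectic compactification $\mathfrak Z$. Let $\delta$ be Brylinski's differential on forms on $Z$, the commutator of $d$ with contraction by the Poisson bivector. The symplectic star operator $\Omega^j\cong\Omega^{2s-j}$ identifies $\delta$ with $\pm d$ \cite{Br}.

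\begin{Corollary}\label{cor:hodge}
\begin{enumerate}
\item For $p\gg0$, the inclusion $H^0(\mathfrak Z,\Omega^\bullet(\log D)(pA))\subset\Omega^\bullet(Z)$ is a quasi-isomorphism for $\delta$.
\item Let $K\supset\CC$ be a field, and let $c\in H^2(Y,K)^G$ satisfy $c^m\neq0$. Then
\[
c^j\colon\Gr_F^{s-j}H^i(Z,K)\xrightarrow{\ \sim\ }\Gr_F^{s+j}H^{i+2j}(Z,K)\qquad(j\geq0).
\]
\item $H^*(Z)$ is Hodge--Tate.
\end{enumerate}
\end{Corollary}
\begin{proof}
The star operator is $\cO$-linear and preserves logarithmic forms, so in (1) we may use $d$. The complex of sheaves $\Omega^\bullet(\log D)(pA)$ computes $H^*(Z)$ for $p\geq0$. Its terms have no higher cohomology for $p\gg0$, and (1) follows.

By Lemma~\ref{lem:H2}, $c$ is represented by an invariant logarithmic $2$-form. Its top power is a nonzero constant times $\sigma^m$, so it is nondegenerate on $\frX$, and therefore on $\mathfrak Z$. It thus gives isomorphisms $\Omega^{s-j}(\log D)\cong\Omega^{s+j}(\log D)$. Degeneration of the Hodge spectral sequence gives (2).

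For (3) we follow \cite{Ha}. Let $e_d(a)$ be the total multiplicity of the type $(a,a+d)$ in $H^*(Z)$. Since $\sigma$ has type $(2,2)$, part (2) gives $e_d(a)=e_d(2s-a)$. Conjugation gives $e_d(a)=e_{-d}(a+d)$. Together these give $e_d(a)=e_d(a+2d)$, so $e_d=0$ for $d\ne0$.
\end{proof}

\section{Quantum cluster algebras}\label{sec:quantum}

\subsection{Quantum scattering diagrams}
Fix a nondegenerate integral skew form $\Lambda$ on $M$ with $\Lambda(\chi_i,-)=c_i\psi_i$ and $c_i>0$. The quantum torus $\cT$ has $R$-basis $z^u$ and product $z^uz^{u'}=q^{\Lambda(u,u')}z^{u+u'}$. The \emph{order} of $\chi=\sum a_i\chi_i$, $a_i\in\NN$, is $|\chi|=\sum a_i$. We complete $\cT$ with respect to order.

A \emph{wall element} on a ray $\rho$ is an automorphism of the completion given by conjugation by $\exp(\sum_{\chi\in\rho}a_\chi z^\chi)$. The $a_\chi$ may lie in $\CC(q)$, but the automorphism must be defined over $R$. If $\Lambda(\chi,M)\subset c\ZZ$ with $c>0$, we have the \emph{elementary} wall element
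\begin{equation}\label{eq:elem}
\Psi_{c,\chi}(z^u)=z^u\prod_{s=1}^{\Lambda(\chi,u)/c}\big(1+q^{c(2s-1)}z^\chi\big),
\end{equation}
with the usual convention when the upper limit is negative. The quantum upper cluster algebra $\cU_q$ consists of the $f\in\cT$ with $\Psi_{c_i,\chi_i}f\in\cT$ for all $i$ \cite{BZ}.

Suppose that a product of such conjugations is defined over $R$ and has a term $a_\chi z^\chi$ of lowest order. Then $b=a_\chi(q^c-q^{-c})$ lies in $R$, where $c$ generates $\Lambda(\chi,M)$. The same term leads \eqref{eq:elem} with $z^\chi$ replaced by $bz^\chi$. Hence the usual order-by-order factorizations can be carried out over $R$. At $q=1$ a wall element becomes $z^u\mapsto z^uf^{\la\mathbf n,u\ra}$, where $\mathbf n\in N$ is the primitive positive multiple of $\Lambda(\rho,-)$. We call $f$ its \emph{function}.

By \cite[Theorem~1.21]{GHKK} there is a unique consistent scattering diagram in $M_{\mathbb R}$ whose incoming walls are $(\psi_i^\perp,\Psi_{c_i,\chi_i})$. A wall carrying an element on $\rho$ lies in $\rho^\perp=\{\Lambda(\rho,-)=0\}$. Every other wall is outgoing, meaning that it does not contain $\rho$. At $q=1$ this is the cluster scattering diagram of \cite{GHKK}. Call $x\in\rho^\perp$ \emph{general} if it lies on no other rational hyperplane. For such $x$, let $g_x$ be the total wall element and $f_x$ its function. By \cite[Theorem~1.13]{GHKK}, $f_x$ is \emph{positive}: it is a product of factors $1+z^\chi$. We say that one positive function \emph{divides} another if its factors occur among those of the other. A wall element is \emph{wild} if its function is positive with infinitely many factors.

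Consider a rank two sublattice on which $\Lambda\neq0$. A product of wall elements on its rays is \emph{ordered} if they occur as outgoing walls do around a joint. Every product can be \emph{sorted} uniquely into an ordered one. Modulo order $>k$, this is done by repeatedly sorting two adjacent factors which are out of order, and deleting factors of order $>k$; compare \cite{Na}. Sorting a pair whose orders sum to $s$ interchanges the pair and inserts factors of order at least $s$. So the sequence $(I_2,I_3,\dots)$ decreases lexicographically, where $I_s$ counts inverted pairs with order sum $s$, and the process stops.

At $q=1$, sorting preserves positivity, even when each factor is marked by its own variable \cite[Proposition~C.13]{GHKK}. Setting marking variables to zero gives the following.
\begin{itemize}
\item[($*$)] Every factor of a positive product survives in the sorted product. Deleting factors before sorting can only delete factors afterwards.
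\end{itemize}

We also recall the rank two cluster diagram, obtained by sorting $\Psi_{c,\chi}$ and $\Psi_{c',\chi'}$. Put
\[
Q(a\chi+a'\chi')=ca^2+c'a'^2-|\Lambda(\chi,\chi')|\,aa'.
\]
By mutation invariance, the walls with $Q>0$ come from the initial walls by reflections, so they are elementary (see \cite[Theorem~1.24 and Example~1.15]{GHKK}, whose argument applies equally to \eqref{eq:elem}). Every rational ray with $Q\le0$ is wild. This is a statement about $q=1$. For $Q<0$ it is the theorem of Gr\"afnitz and Luo \cite{GrL} that the lattice points of this cone all occur as exponents of factors. A rational ray with $Q=0$ occurs only in affine type, where the wall function is a known rational function with a pole.

\begin{Lemma}\label{lem:two}
Let $g,g'$ be out of order, each elementary or wild. Their sorted product consists of elementary and wild elements.
\end{Lemma}
\begin{proof}
We have just treated two elementary elements. Let $g'$ be wild, on the ray of a primitive vector $\chi'$. Its function has factors $1+z^{j\chi'}$ with $j$ arbitrarily large. Such a factor is the function of $\Psi_{jc',j\chi'}$, where $c'$ generates $\Lambda(\chi',M)$.

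Suppose $g=\Psi_{c,\chi}$, and put $w=|\Lambda(\chi,\chi')|$. Moving $g$ past $g'$ replaces $z^{\chi'}$ in the exponent defining $g'$ by $z^{\chi'}$ times a polynomial of degree $w/c$ in $z^\chi$. So, apart from $g$, all sorted factors lie in the cone spanned by $\chi'$ and $\chi'+(w/c)\chi$. The two boundary rays carry $g'$ and its image under a transvection, which are wild. For the pair $\Psi_{c,\chi},\Psi_{jc',j\chi'}$ we have
\[
Q(a\chi+a'\chi')=ca^2+(c'/j)a'^2-waa'.
\]
This is negative on any given interior ray once $j$ is large. By ($*$), all interior rays are wild.

If $g$ is also wild, we may likewise replace $c$ by $c/i$ with $i$ large. Then every ray between the two is wild.
\end{proof}

\begin{Proposition}\label{prop:tame}
Let $x$ be general and $f_x$ a polynomial. For every $k$, modulo order $>k$, the element $g_x$ is a product of elementary elements whose function divides $f_x$.
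\end{Proposition}
\begin{proof}
We use induction on $k$, and follow the half-line $x+\rho$ from infinity down to $x$. Modulo order $>k$, the wall element is initial or trivial far out, and it changes at finitely many points $y$. We show that the assertion persists across each of them.

As $x$ is general, the vectors $\chi$ with $\Lambda(\chi,y)=0$ form a lattice of rank two on which $\Lambda\ne0$. For a ray $\rho'$ in it, let $g^\pm_{\rho'}$ be the limit of the wall elements at general points of $y\pm\rho'$ tending to $y$. Consistency at $y$ says that the $g^-_{\rho'}$ are obtained by sorting the oppositely ordered product of the $g^+_{\rho'}$. By ($*$), wall functions only gain factors as one moves in the direction $-\rho'$. So the function of $g_\rho^-$ divides $f_x$, and $g_\rho^-$ is not wild.

If $g^+_{\rho'}$ is not wild, the functions at general points of $y+\rho'$ are polynomials. By induction on $k$, it then agrees modulo order $\geq k$ with a product of elementary elements whose function divides its own. For $\rho'=\rho$ we know this modulo order $>k$. Substitute these products. The errors have order $k$ and lie on other rays, so modulo order $>k$ they are central and do not affect $\rho$.

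Now sort by adjacent pairs. By Lemma~\ref{lem:two}, every factor produced is elementary or wild. By ($*$), the product of the functions of the factors on $\rho$ divides the function of $g^-_\rho$. Hence none of these factors is wild.
\end{proof}

\subsection{Quantum theta bases}
Quantum theta functions $\theta^q_u$ are sums over broken lines, defined as in \cite{GHKK} using the elements $g_x$. They transform by wall crossing when the endpoint moves \cite{Ma}, and they specialize to $\theta_u$ at $q=1$. Unless stated otherwise, the endpoint lies in the positive chamber.

\begin{Theorem}\label{thm:theta}
Suppose that $\cU$ has a theta basis. Then $\theta_u^q$ lies in $\cU_q$ and has Newton polytope $P(u)$. Every $f\in\cU_q$ is a unique $R$-linear combination of the $\theta^q_u$, and only those with $P(u)$ inside the Newton polytope of $f$ occur.
\end{Theorem}
\begin{proof}
Fix an endpoint in the positive chamber or an adjacent one. Consider a quantum broken line with initial exponent $u$ and final exponent $e$. At a bend $x$, its exponent changes from some $w$ to $w+\chi$. If $f_x$ is a polynomial, Proposition~\ref{prop:tame} and \eqref{eq:elem} give $|\chi|\le|\la\mathbf n,w\ra|\deg f_x$. Whether or not $f_x$ is a polynomial, it therefore contains a monomial $z^{\chi'}$ with $|\chi|\leq|\la\mathbf n,w\ra|\,|\chi'|$. By positivity, $z^{p\chi}$ occurs in $f_x^{p|\la\mathbf n,w\ra|}$ when $p$ is sufficiently divisible.

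So the same path, with all exponents multiplied by $p$, is a classical broken line. Thus $pe$ is an exponent of $\theta_{pu}$, and hence of $\theta_u^p$. It follows that $e$ lies in the Newton polytope of $\theta_u$ for this endpoint. Therefore $\theta^q_u$ is a Laurent polynomial in the initial and adjacent tori, with the classical Newton polytope.

For a polytope $P$, let $V_P\subset\cU_q$ be the $R$-module of elements with exponents in $P$. The quotient $V_P/(q-1)$ embeds in the corresponding subspace of $\cU$. By valuative independence, that subspace has dimension $\#\{u\mid P(u)\subset P\}$. So the $\theta^q_u$ with $P(u)\subset P$ span $V_P$ over $\CC(q)$. They are unitriangular with respect to monomials, so they span over $R$.
\end{proof}

\subsection{The mirror at a root of unity}\label{sec:root}
We apply this to the dual seed. Choose $\ell>0$ such that $\ck\Lambda(u,u')=\ell\la\iota^{-1}u,u'\ra$ is integral on $\ck M$. Then $\ck\Lambda(\ck\chi_i,-)=(\ell/\ell_i)\ck\psi_i$. Put
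\[
\cB=\ck\cU_q\rtimes\Gamma,\qquad \zeta=e^{\pi i/\ell}.
\]
The group $\Gamma^*$ acts on $\cB$ by rescaling the elements of $\Gamma$. By Theorem~\ref{thm:theta}, $\cB$ is free over $R$, and its fiber at $q=1$ is $\cO(\ck U)\rtimes\Gamma$.

\begin{Example}
In Example~\ref{ex:basic}, $\ck\cU_q$ is generated by $x,x',y^{\pm1}$, with $xy=q^2yx$ and $xx'=1+qy$. If $q^2$ is a primitive $d$th root of unity, a generator $\gamma$ of $\Gamma$ acts as conjugation by $y$. The elements $x^d$, $x'^d$ and $y\gamma^{-1}$ are central in $\cB$. Up to signs, they satisfy the equation of $U$.
\end{Example}

In general, write $[\mu]\in\Gamma$ for the class of $\mu\in M$, and define
\[
\Fr\colon\CC[M]\to\ck\cT_\zeta\rtimes\Gamma,\qquad z^\mu\mapsto z^{\iota\mu}[-\mu].
\]
The target is a twisted group algebra of $\ck M\times\Gamma$. The element $z^u\gamma$ is central exactly when $u=\iota\mu$ and $\gamma=[-\mu]$ for some $\mu\in M$. Since $\iota M\subset2N$, the map $\Fr$ is a $\Gamma^*$-equivariant ring isomorphism onto the center. The target is an Azumaya algebra over this center.

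\begin{Lemma}\label{lem:frob}
We have $\Fr(\theta_\mu)=\ck\theta^{\,\zeta}_{\iota\mu}[-\mu]$ and $\ck P(\iota\mu)=\iota P(\mu)$.
\end{Lemma}
\begin{proof}
The wall elements of the dual seed commute with $\Gamma$, so at $q=\zeta$ they preserve the center. An element on $\rho$ multiplies a central monomial $z^u\gamma$ by a central series. This series is multiplicative in $u$ and trivial if $\ck\Lambda(\rho,u)=0$. We thus get a consistent classical scattering diagram for $\CC[M]$.

We have $\la\ck\psi_i,\iota\mu\ra=\ell_i\la\psi_i,\mu\ra$, and $\ell_i$ is even. So the identity
\[
\prod_{s=1}^{\ell_i}\big(1+e^{\pi i(2s-1)/\ell_i}y\big)=1+y^{\ell_i}
\]
shows that the incoming walls act on the center by $\Psi_i$. By uniqueness, the diagram is that of $\frs$. Broken lines correspond, which proves the first formula.

Theorem~\ref{thm:theta} now gives $\iota P(\mu)\subset\ck P(\iota\mu)$. Exchange the two seeds and replace $\iota$ by $p\iota^{-1}$, with $p$ divisible. This gives $p\iota^{-1}\ck P(\iota\mu)\subset P(p\mu)\subset pP(\mu)$, which is the opposite inclusion.
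\end{proof}

We now extend $\cB$ over the boundary near each of the two special points. Set $q=q_0e^\hbar$, where
\[
(q_0,Y,G)=(1,\ck U,\Gamma)\quad\text{or}\quad(\zeta,U,\Gamma^*).
\]
Apply Proposition~\ref{prop:compact} to $Y$. If $q_0=1$, put $w_j=\nu_j$. If $q_0=\zeta$, put $w_j=e\nu_j\circ\iota^{-1}$, where $e>0$ makes these integral on $\ck M$. In the second case we replace $\nu_j$ by $e\nu_j$. This replaces $S$ and $W$ by their base changes along $t_j\mapsto t_j^e$, and $A$ by $eA$. It does not change the relative forms of degree $pA$.

For $u\in\ck M$, define $\varphi(u)\in\NN^k$ by $\varphi_j(u)=\max(0,-\min_{\ck P(u)}w_j)$. Let $F_\alpha$ be the $\CC[[\hbar]]$-span of the $\ck\theta^q_u\gamma$ with $\varphi(u)\leq\alpha$. By Theorem~\ref{thm:theta},
\[
\cS=\bigoplus_{\alpha\in\NN^k}F_\alpha\,t^\alpha
\]
is an algebra. It is free over $\CC[[\hbar]][t]$, with basis $\ck\theta^q_u\gamma\,t^{\varphi(u)}$. Put $\cS_0=\cS/\hbar$. For $q_0=1$, valuative independence gives $\cS_0=S\rtimes\Gamma$.

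\begin{Proposition}\label{prop:azumaya}
For $q_0=\zeta$, the algebra $\cS_0$ is finite over $S$ and Azumaya over $W$. In particular $\cB/(q-\zeta)$ is an Azumaya algebra on $U$. The induced Poisson bracket on $U$ is a nonzero multiple of $\sigma^{-1}$.
\end{Proposition}
\begin{proof}
By Lemma~\ref{lem:frob} and valuative independence, $\Fr$ embeds $S$ in the center of $\cS_0$. The normalized trace of $\ck\cT_\zeta\rtimes\Gamma$ is the projection onto central monomials. It does not enlarge Newton polytopes, and it commutes with the mutations, so it maps $\cS_0$ into $S$. Also $\cS_0$ contains $\Gamma$ and, up to powers of $t$, the monomials of the positive chamber. So it spans the generic fiber of this Azumaya algebra. By nondegeneracy of the trace form, $\cS_0$ is finite over $S$.

For $s\in S$ with a lift $\tilde s\in\cS$, the operator $\hbar^{-1}[\tilde s,-]$ induces a $\CC[t]$-linear derivation of $\cS_0$. A computation with monomials shows that on the center it is a fixed nonzero multiple of the Hamiltonian vector field of $s$. These vector fields span the tangent spaces to the fibers of $W\to\AA^k$. They preserve the Fitting ideals of the restriction of $\cS_0$ to a fiber, so this restriction is locally free. Since $\cS_0$ is flat over $\AA^k$, it is locally free on $W$.

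The non-Azumaya locus in $W$ is therefore a divisor, cut out by the determinant of $\cS_0\otimes\cS_0^{\rm op}\to\operatorname{End}(\cS_0)$. It is invariant under the Hamiltonian vector fields and under $\mathbb G_m^k$. Since $U$ is connected, it is a union of some of the irreducible divisors $\{t_j=0\}$.

At the generic point of $\{t_j=0\}$, taking initial forms with respect to $w_j$ maps the fiber of $\cS_0$ to the generic fiber of $(\ck\cT_\zeta\rtimes\Gamma)[t_i^{\pm1}\colon i\ne j]$. This map is onto, because its image contains $\Gamma$ and the monomials of the positive chamber. By local freeness the two algebras have the same dimension. So the fiber is central simple, and the divisor is empty.
\end{proof}

\section{The mirror theorem}\label{sec:mirror}

\subsection{Formal quantizations}
For a homological complex $C$ of $\hbar$-torsion-free modules, let $\eta C\subset C[\hbar^{-1}]$ be the subcomplex
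\[
(\eta C)_j=\{x\in\hbar^{-j}C_j\mid dx\in\hbar^{-j+1}C_{j-1}\}.
\]
Then $\eta C/\hbar$ is quasi-isomorphic to the \emph{Bockstein complex}, namely $H_\bullet(C/\hbar)$ with the Bockstein differential \cite[Proposition~6.12]{BMS}.

\begin{Lemma}\label{lem:bock}
Let $C\to C'$ be a map of complexes of complete torsion-free $\CC[[\hbar]]$-modules. If it is an isomorphism on the homology of the Bockstein complexes in degrees $\leq j+1$, then $H_j(C)[\hbar^{-1}]\cong H_j(C')[\hbar^{-1}]$.
\end{Lemma}
\begin{proof}
The cone of $\eta C\to\eta C'$ is complete and torsion-free. Modulo $\hbar$ it is exact in degrees $\le j+1$, so it is exact in those degrees. Finally $\eta C[\hbar^{-1}]=C[\hbar^{-1}]$.
\end{proof}

Applying $q\,d/dq$ to the structure constants of $\cB$ gives its Kodaira--Spencer class $\kappa\in\HH^2(\cB)$. This class is $\Gamma^*$-invariant. By cap product it acts on Hochschild homology with degree $-2$.

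Fix $q_0$. Let $C$ be the Hochschild complex of $\cB\otimes_R\CC[[\hbar]]$ over $\CC[[\hbar]]$, and let $\widehat C$ be its $\hbar$-adic completion. Put $\mathbf H^*=H^*_{\rm orb}(U^\vee)$ if $q_0=1$, and $\mathbf H^*=H^*(U)$ if $q_0=\zeta$. In the first case $\Gamma^*$ acts on the sector $\gamma$ through the character $\gamma$.

\begin{Proposition}\label{prop:formal}
The Bockstein complex of $\widehat C$ is $\big(\bigoplus_\gamma\Omega^\bullet(\ck U^\gamma)\big)^\Gamma$ if $q_0=1$, and $\Omega^\bullet(U)$ if $q_0=\zeta$. Its differential is a nonzero multiple of $\delta$. There is a $\Gamma^*$-equivariant isomorphism
\[
H_j(\widehat C)[\hbar^{-1}]\cong\mathbf H^{n-j}((\hbar)).
\]
It carries $\kappa$ to cup product with a class $c\in H^2(Y)^G((\hbar))$ satisfying $c^m\neq0$.
\end{Proposition}
\begin{proof}
This is the standard calculation of \cite{Br,NT,NPPT,DE}. We recall it in order to follow $\kappa$. Let $B$ be the completion of $\ck\cU_q$ if $q_0=1$, and of $\cB$ if $q_0=\zeta$. In the first case $\widehat C$ is quasi-isomorphic to the $\Gamma$-invariants in the sum over $\gamma$ of the $\gamma$-twisted Hochschild complexes of $B$. In the second case only the untwisted complex occurs. In both cases $B/\hbar$ is Azumaya on $Y$. The homology of a twisted complex modulo $\hbar$ is $\Omega^\bullet(Y^\gamma)$, by the Hochschild--Kostant--Rosenberg theorem and \cite{CW}.

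Polydifferential cochains compute the Hochschild cohomology of $B/\hbar$. So after an equivariant change of trivialization, the product of $B$ and the cocycle $\kappa$ are bidifferential. Thus $B$ defines a sheaf of algebras on $Y^{\rm an}$. Locally it is a matrix algebra over the Moyal algebra, with $\gamma$ acting linearly. Let $\cC^\bullet$ be its sheaf of polydifferential cochains. Let $\cC_\bullet$ be its sheaf of $\gamma$-twisted chains, completed along the diagonal copy of $Y^\gamma$. The calculation for the Moyal algebra gives the following.
\begin{itemize}
\item The cohomology of $\cC^\bullet$ is the constant sheaf $\CC[[\hbar]]$ in degree zero, and is killed by $\hbar$ in positive degrees.
\item Along a component $Z$ of $Y^\gamma$, the Bockstein complex of $\cC_\bullet$ is $(\Omega^\bullet_Z,\delta)$, up to scale. Moreover $\eta\cC_\bullet$ is canonically quasi-isomorphic to the constant sheaf $\CC[[\hbar]]_Z$ in degree $\dim Z$.
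\end{itemize}
For the gluing of these local identifications, see \cite[Section~6.3]{KaS} in the Azumaya case and \cite{NPPT,DE} for $\gamma\neq1$.

Algebraic chains map to global sections of $\cC_\bullet$. By Grothendieck's comparison theorem, this is a quasi-isomorphism on Bockstein complexes. Lemma~\ref{lem:bock} gives the asserted isomorphism, because $\dim Z-j=(n-j)-2f_Z$.

Up to a power of $\hbar$, the class $\kappa\in H^2(Y^{\rm an},\cC^\bullet)$ comes from an invariant class of the constant sheaf. So it acts by cup product with some $c$. Modulo $\hbar$, the cap product with $\kappa$ is contraction with a nonzero multiple of the Poisson bivector. Under the star operator this becomes multiplication by $\sigma$. The homology of $\eta\widehat C$ is free, with reduction $\mathbf H^*$, and $\hbar^2\kappa$ acts on it with this reduction. Since $[\sigma]^m\neq0$, we have $c^m\neq0$.
\end{proof}

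\subsection{Hochschild homology for generic $q$}
The main theorem will follow from the fact that completion loses nothing.

\begin{Theorem}\label{thm:compare}
For $q_0=1$ and for $q_0=\zeta$, the natural map
\[
\HH_j\big(\cB\otimes_R\CC(q)\big)\otimes_{\CC(q)}\CC((\hbar))=H_j(C)[\hbar^{-1}]\longrightarrow H_j(\widehat C)[\hbar^{-1}]
\]
is an isomorphism for all $j$.
\end{Theorem}
\begin{proof}
Let $C^{(p)}$ be the part of degree $pA$ in the Hochschild complex of $\cS$ relative to $\CC[[\hbar]][t]$. Setting $t=1$ identifies it with the subcomplex of $C$ spanned by the tensors
\[
\ck\theta^q_{u_0}\gamma_0\otimes\dots\otimes\ck\theta^q_{u_i}\gamma_i,\qquad \varphi(u_0)+\dots+\varphi(u_i)\le pA.
\]
The graded pieces of $\cS_0$ are finite dimensional. So each term of $C^{(p)}$ is free of finite rank, and in particular complete. All coefficients of $A$ are positive, so $C=\bigcup_pC^{(p)}$.

The homology of $C^{(p)}/\hbar$ is the part of degree $pA$ in $\HH_\bullet(\cS_0/\CC[t])$. The algebra $\cS_0$ is finite over a finitely generated central subalgebra, namely $S^\Gamma$ or $S$. Hence each $\HH_i(\cS_0/\CC[t])$ is a finitely generated graded module over that subalgebra, and its formation commutes with localization. Over $W$ it equals
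\[
\Big(\bigoplus_\gamma\Omega^i_{W^\gamma/\AA^k}\Big)^\Gamma\quad\text{if }q_0=1,\qquad\qquad
\Omega^i_{W/\AA^k}\quad\text{if }q_0=\zeta .
\]
This uses the smoothness of $W\to\AA^k$ and, in the second case, Proposition~\ref{prop:azumaya} and \cite{CW}.

By Serre's theorem, for $p\gg0$ the part of degree $pA$ of such a module depends only on its restriction to $W$. Relative forms on $W$ of degree $pA$ are the sections of $\Omega^i_\frX(\log D)(pA)$, and likewise on the fixed loci. Fix $j$. For $p\gg0$ and $i\le j+2$, the map $H_i(C^{(p)}/\hbar)\to H_i(\widehat C/\hbar)$ is therefore the inclusion of these sections among all forms, summed over the fixed components and restricted to invariants when $q_0=1$.

By Corollary~\ref{cor:hodge}(1) and Proposition~\ref{prop:formal}, the map $C^{(p)}\to\widehat C$ is an isomorphism on Bockstein homology in degrees $\leq j+1$. Lemma~\ref{lem:bock} gives
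\[
H_j(C^{(p)})[\hbar^{-1}]\cong H_j(\widehat C)[\hbar^{-1}]\qquad\text{for all }p\gg0.
\]
Taking the colimit over $p$ proves the theorem.
\end{proof}

The argument at $q_0=1$ works equally without the crossed product, for any compatible form $\Lambda$, and for either seed. This gives the second theorem of the introduction.

\begin{Corollary}
For a regular seed, $\HH_j(\cU_q\otimes\CC(q))$ has the same dimension as $H^{n-j}(U)$.
\end{Corollary}

\subsection{Mirror symmetry for Hodge numbers}
\begin{Theorem}\label{thm:main}
For a regular seed, $H^*(U)$ and $H^*_{\rm orb}(U^\vee)$ are Hodge--Tate, and
\[
h^{a,b}(U)_\gamma=h^{n-a,b}_\gamma(U^\vee)\qquad\text{for all }a,b\text{ and all }\gamma\in\Gamma.
\]
\end{Theorem}
\begin{proof}
The first assertion is Corollary~\ref{cor:hodge}(3). Put $V=\HH_\bullet(\cB\otimes_R\CC(q))$. By Theorem~\ref{thm:compare} and Proposition~\ref{prop:formal}, $V$ is finite dimensional, so $\kappa$ is nilpotent on it. Its monodromy filtration is the unique decreasing filtration $\Phi$ such that
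\[
\kappa\,\Phi^a\subset\Phi^{a+2},\qquad \kappa^s\colon\Gr_\Phi^{m-s}V\xrightarrow{\ \sim\ }\Gr_\Phi^{m+s}V\quad(s\geq0).
\]
By uniqueness, $\Phi$ is compatible with the grading, with the action of $\Gamma^*$, and with extension of scalars.

Expand at $q=\zeta$. Then $V_j$ becomes $H^{n-j}(U)((\hbar))$, and $\kappa$ becomes cup product with an invariant class $c$ with $c^m\neq0$. By Corollary~\ref{cor:hodge}(2), the Hodge filtration has the two properties above. So it equals $\Phi$.

Expand instead at $q=1$. Then $V_j$ becomes $H^{n-j}_{\rm orb}(U^\vee)((\hbar))$. On a fixed component $Z$, the symmetry of Corollary~\ref{cor:hodge}(2) is centered at $\frac12\dim Z=m-f_Z$. The Tate twist moves this center to $m$. So $\Phi$ is again the Hodge filtration.

Both identifications are $\Gamma^*$-equivariant. Computing the dimension of $\Gr^a_\Phi(V_{n-a-b})_\gamma$ in the two ways gives
\[
h^{a,b}(U)_\gamma=h^{a,b}_\gamma(U^\vee).
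\]
Finally, $\kappa$ raises the Hodge index and the cohomological degree by two each, so it preserves $b$. Its Lefschetz property gives $h^{a,b}_\gamma(U^\vee)=h^{n-a,b}_\gamma(U^\vee)$.
\end{proof}

\end{document}
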